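# Ricci flow converges to a geometric decomposition, but not always to the canonical one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every immortal Ricci flow on a closed orientable 3-manifold converges, after rescaling, to a geometric decomposition. Each Seifert piece collapses to a single finite-area hyperbolic orbifold, with no need for subsequences. The decomposition need not be the canonical one. On a surface of genus at least two times a circle, an open set of initial metrics gives flows that split the manifold along a torus, have diameter of order √t log t, and never become locally homogeneous. This disproves a conjecture of Lott and answers several questions of Bamler.

## 1. Introduction

Let $g_t$ be an immortal Ricci flow on a closed connected orientable 3-manifold $M$. Does $t^{-1}g_t$ exhibit Thurston's geometric decomposition as $t\to\infty$? The following was known.

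- Perelman [P2], building on work of Hamilton, showed that the hyperbolic pieces appear as limits.
- Bamler [B0] proved that $|\mathrm{Rm}|\le C/t$, that Ricci flow with surgery has only finitely many surgeries, and that the rest of $M$ collapses along incompressible circles and tori. A main tool is his area estimate for simplicial complexes [BB]. He left open whether the collapsed pieces approach any standard geometry, and whether the decomposition is minimal.
- Lott [L1] obtained homogeneous limits under the assumption $\operatorname{diam}g_t=O(\sqrt t)$. He expected this assumption to hold whenever $M$ admits a locally homogeneous metric [L1, Remark 1.4], [L2, §1.4]. In 2026 he proved it for the geometries $\mathbb R^3$, Nil and Sol [L2]. The cases $\mathbb H^2\times\mathbb R$ and $\widetilde{SL_2}$ remained open, even for circle-invariant flows.
- For warped products over a surface of higher genus, Lott and Sesum [LS] showed that the thick part of the base becomes hyperbolic.

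Below, $\mathbb H^2$ has curvature $-\frac12$ and $\mathbb H^3$ has curvature $-\frac14$. "Hyperbolic" refers to these normalizations.

**Theorem A.** *Suppose that $M$ is not modelled on $\mathbb R^3$, Nil or Sol. For every immortal Ricci flow $g_t$ on $M$ there are complete finite-volume spaces $O_1,\dots,O_k$, each a hyperbolic 3-manifold or a hyperbolic 2-orbifold, and points $x_j(t)\in M$, with the following properties.*

1. *As $t\to\infty$, $(M,t^{-1}g_t,x_j(t))$ converges to $O_j$ in the pointed Gromov–Hausdorff sense. The universal covers converge smoothly to $\mathbb H^3$ or $\mathbb H^2\times\mathbb R$. The rescaled distances between the $x_j(t)$ tend to infinity.*
2. *Truncate the cusps of the $O_j$ sufficiently deeply. For large $t$, the corresponding regions of $M$ are diffeomorphic to the truncations or Seifert fibred over them. They have incompressible boundary, and each complementary component is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle. The isotopy class of this decomposition is eventually constant.*
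3. *$\operatorname{diam}g_t\le t^{1/2+o(1)}$.*

The three excluded geometries are exactly those treated in [L2].

**Theorem B.** *Let $M$ be Seifert fibred over a closed hyperbolic orbifold $\Sigma$. Let $c_1,\dots,c_m$, $m\ge1$, be disjoint two-sided simple closed curves that avoid the cone points. Suppose that all complementary components $\Sigma_1,\dots,\Sigma_k$ have negative orbifold Euler characteristic, and that the two sides of each $c_i$ lie in different components. Then there is a nonempty open set of metrics on $M$ whose Ricci flows are immortal and satisfy the following.*

1. *The decomposition in Theorem A is along the tori over $c_1,\dots,c_m$.*
2. *$C^{-1}\sqrt t\log t\le\operatorname{diam}g_t\le C\sqrt t\log t$ for large $t$.*
3. *For every sequence $t_i\to\infty$ there are base points for which $(\widetilde M,t_i^{-1}g_{t_i})$ subconverges to a manifold that is not homogeneous.*
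4. *$\liminf_{t\to\infty}\,t\cdot\min\mathrm{Ric}_{g_t}<-\frac12$.*

Theorem B applies to every oriented circle bundle over an oriented surface of genus at least two. So Lott's conjecture fails in both remaining geometries.

In the numbering of [B0], Theorem A answers Question 1.5 (no redundant $T^2\times I$ pieces) and the convergence part of Question 1.8 affirmatively. Theorem B answers Questions 1.6 (minimality), 1.7 (diameter) and 1.9 (curvature pinching) negatively. We do not classify the limits based deep inside the necks.

The mechanism behind Theorem B is simple. If the logarithm of the fibre length jumps by $\delta$ across a short geodesic of length $\ell$ in the base, its Dirichlet energy is about $\delta^2\ell$. When $\ell$ is very small, the flow removes this energy by shrinking $\ell$ rather than $\delta$. This resembles collar degeneration in Teichmüller harmonic map flow [RT].

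Throughout, $\tau=\log t$ and $g(\tau)=t^{-1}g_t$, so that $\partial_\tau g=-2\mathrm{Ric}-g$. "Flow" means a solution of this equation.

## 2. Flows with a Killing field

Let $X$ be a nowhere vanishing Killing field, defined up to sign. Put
$$u=\log|X|,\quad \theta=e^{-u}X^\flat,\quad h=g-\theta^2,\quad f=*(\theta\wedge d\theta),$$
$$K=\sec(\ker\theta)+\tfrac34f^2,\quad dA=e^{-u}dV.$$
We take $\operatorname{div}$ and $\Delta=\operatorname{div}\nabla$ with respect to $dA$. On invariant objects these are the operators of the local quotient surface, which has metric $h$, curvature $K$ and area element $dA$. Put
$$q=|\nabla u|^2,\qquad P=2K+1-q,\qquad Q=q^2+2(\Delta u)^2 .$$

We have $|\nabla X|^2=(2q+\frac12f^2)|X|^2$ and $\nabla^2X=\mathrm{Rm}*X$. So bounds on $|\nabla X|/|X|$, the curvature and its derivatives give bounds on all derivatives of $\nabla u$, $f$ and $P$.

The vertical, horizontal and mixed parts of the Ricci tensor are
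$$\tfrac12f^2-\Delta u-q,\qquad (K-\tfrac12f^2)h-\nabla^2u-du\otimes du,\qquad \pm\tfrac12*_h(df+2f\,du).\tag{1}$$

Suppose that $g$ is a flow and $X$ is independent of $\tau$. Set $D=\partial_\tau-\mathcal L_{\nabla u}$. Then (1) gives the reduced equations (compare [L1]):
$$Dh=(f^2-P-q)h+2\,du\otimes du,\quad D\,dA=(f^2-P)\,dA,\quad Du=\Delta u-\tfrac12(1+f^2),\tag{2}$$
$$D(e^{-u}f\,dA)=\operatorname{div}\big(e^{-2u}\nabla(e^uf)\big)\,dA.\tag{3}$$
Equation (3) is equivalent to
$$Df=\Delta f+\big(-\tfrac12+P-q+2\Delta u-\tfrac32f^2\big)f.\tag{3'}$$

A variation $v$ of $h$ changes $2K$ by $\operatorname{div}\operatorname{div}v-\Delta\operatorname{tr}v-K\operatorname{tr}v$. With (2) this gives
$$D(q\,dA)=\big(2\operatorname{div}(\Delta u\,\nabla u)-Q-\nabla u\cdot\nabla f^2\big)\,dA,\tag{4}$$
$$D(P\,dA)=\big(\Delta(P-f^2)-P+Q+\nabla u\cdot\nabla f^2+f^2\big)\,dA.\tag{5}$$
For $f=0$ these identities go back to [Li] and [LS]. Finally, when $q$ and $f$ are bounded,
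$$Dg=(2\Delta u-1)\theta^2+O(|P|+q+|f|+|\nabla f|).\tag{6}$$

## 3. Proof of Theorem B

### Initial data

Fix a complete finite-area hyperbolic metric on each $\Sigma_j$. We will choose small constants $\delta$, $s$ and $\lambda$, in that order.

Let $h_s$ be hyperbolic metrics on $\Sigma$ in which each $c_i$ is a geodesic of length $s$, and which converge to the fixed metrics as $s\to0$. Let $Z_i$ be the collar about $c_i$ bounded by equidistant curves of a fixed small length. Let $\Theta_j\subset\Sigma_j$ be the components of the complement of the collars, and let $\Theta$ be the 1-neighbourhood of their union. The geometry of $\Theta$ is controlled independently of $s$.

Let $v=j/k$ on $\Sigma_j$, except within distance 1 of the $c_i$, where we interpolate by a fixed function of the signed distance. Choose a connection form $\alpha$ with period one on regular fibres, and put
$$\bar g(0)=h_s+\lambda^2e^{2\delta v}\alpha^2 .$$
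Let $g(0)$ be any smooth metric with $\sup|g(0)-\bar g(0)|<\lambda$. We write $\epsilon$ for quantities that tend to zero with $\lambda$ when $\delta$ and $s$ are fixed. We may always assume $\epsilon\le s$.

### The flow is immortal and stays locally close to $\mathbb H^2\times\mathbb R$

We use the averaging and restarting device of [L2]. It rests on the standard Ricci–DeTurck estimates [Sh], [Si], in the following form. Suppose that $\bar g$ is a flow with bounded curvature on $[n,n+1]$ and that $\varepsilon_n=\sup|g(n)-\bar g(n)|$ is small. Then the Ricci–DeTurck flow of $g(n)$ with background $\bar g$ exists on $[n,n+1]$, and
$$|\nabla^j(g-\bar g)|\le C_j\varepsilon_n\quad\text{at time }n+1.$$
The constants do not depend on the injectivity radius, since one can lift by the exponential map.

On $[n,n+1]$, let $\bar g$ be the invariant flow starting at $\bar g(n)$, and let $g$ be this Ricci–DeTurck flow. At time $n+1$, replace $\bar g$ by the average of $g(n+1)$ over the local circle action. Then $\bar g$ jumps by at most $C_j\varepsilon_n$ in $C^j$. Moreover $\varepsilon_{n+1}$ is at most the supremum of $|\mathcal L_X(g-\bar g)|$ before the jump, so
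$$\varepsilon_{n+1}\le C\sup(|X|+|\nabla X|)\,\varepsilon_n.\tag{7}$$
Up to diffeomorphisms, $g$ is the flow starting at $g(0)$.

From now on $h,u,f$ refer to $\bar g$. We regard them as objects on $\Sigma$, in the gauge in which $D=\partial_\tau$. Put $w=u+\tau/2-\log\lambda$. Suppose that up to some time
$$|w|\le1,\qquad |P|,\ |\nabla u|,\ |\nabla^2u|,\ |f|,\ |\nabla f|\le10^{-2}.$$
By (1) and Shi's estimates, the curvature and all derivatives used below have universal bounds. We improve the assumed bounds in four steps.

- By (7), $\varepsilon_n\le\lambda e^{-n}$.
- The coefficient of $f$ in (3′) is at most $-\frac14$. So $f$ and its derivatives are at most $\epsilon e^{-\tau/4}$.
- Since $\partial_\tau w=\Delta w-\frac12f^2$, we have $-\delta/2\le w\le3\delta/2$. Interpolation gives $|\nabla u|+|\nabla^2u|\le C\delta^{1/2}$.
- By (2) and (5),
$$\partial_\tau P=\Delta P-(1-P)P+Q+O(\epsilon e^{-\tau/4}).\tag{8}$$
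Hence $|P|\le C\delta$.

For small $\delta$ the assumed bounds therefore hold for all time. In particular, with a universal constant $C$,
$$-1\le K\le-\tfrac14,\qquad|\partial_\tau h|\le C\delta,\qquad \operatorname{osc}w\le 2\delta.\tag{9}$$
The area of $\Sigma$ is bounded, by Gauss–Bonnet. The flow $g$ is immortal, and $g-\bar g\to0$ with all derivatives.

### The collars pinch

Suppose that up to some time
$$h(\tau)\text{ is }C^2\text{-close to }h_s\text{ on }\Theta,\qquad |w-\delta v|\le\delta/(4k)\text{ on }\Theta.\tag{10}$$
The closeness required depends only on the fixed cusped metrics, and it keeps each $Z_i$ strictly convex. Thus $Z_i$ contains a unique simple closed geodesic $c_i(\tau)$, of length $\ell_i$. In Fermi coordinates,
$$Z_i=\{r_-(y)\le r\le r_+(y)\},\qquad y\in\mathbb R/\ell_i\mathbb Z,\qquad h=dr^2+J^2dy^2 .$$
By (9), $\cosh(r/2)\le J\le\cosh r$, and $J/\cosh(r/2)$ increases with $|r|$. Put
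$$\ell=\max_i\ell_i,\qquad E=\int q\,dA,\qquad \Pi=\int|P|\,dA.$$

**Lemma 1.** *Under (10),*
$$\ell\le C_\delta\min\Big(E,\int q^2dA\Big),\qquad E\le C_1\Big(\ell+\int(\Delta u)^2dA\Big).$$
*The constants are independent of $s$ and $\lambda$, and $C_1$ is also independent of $\delta$.*

*Proof.* Along each normal geodesic across $Z_i$, the function $u$ changes by at least $\delta/(2k)$. Since $J\ge\cosh(r/2)$, Hölder's inequality gives $\int|u_r|^pJ\,dr\ge c_\delta$ for $p=2,4$. Integrating in $y$ proves the first claim.

Let $\bar u_j$ be the mean of $u$ on $\Theta_j$. On the component of $\Sigma\setminus\bigcup c_i(\tau)$ containing $\Theta_j$, put $z=u-\bar u_j$. Since $\int_0^rJ\le2J(r)$ for $r\ge0$, integration by parts gives
$$\int_0^{r_+}z^2J\,dr\le C\,z^2J\big|_{r_+}+C\int_0^{r_+}z_r^2J\,dr ,$$
and similarly for $r\le0$. The measure $J\,dy$ is at most arclength on $\partial Z_i$. The trace and Poincaré inequalities on $\Theta_j$ therefore give $\int_\Sigma z^2dA\le CE$.

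Now integrate by parts on each component. Since $|z|,|\nabla u|\le1$,
$$E\le-\int z\,\Delta u\,dA+C\ell\le CE^{1/2}\|\Delta u\|_{L^2}+C\ell .$$
This proves the second claim. ∎

By (4), (5) and Kato's inequality,
$$E'\le-\int Q\,dA+\epsilon e^{-\tau/4},\qquad \Pi'\le-\Pi+\int Q\,dA+\epsilon e^{-\tau/4}.\tag{11}$$
The jumps at integer times are also at most $\epsilon e^{-\tau/4}$.

Lemma 1 gives $E\le C_\delta\int Q\,dA$. Initially $E=\Pi\le Cs$. Applying (11) to $2E+\Pi$, we obtain
$$\ell+E+\Pi\le C_\delta\,s\,e^{-c\tau},\qquad c=c(\delta)>0.\tag{12}$$
By interpolation, the $C^3(\Theta)$-norms of $P$ and $\nabla u$ are bounded by a fixed positive power of the right side. By (2), the total change of $h$ in $C^2(\Theta)$, and of $w$ on $\Theta$, tends to zero with $s$. So for small $s$, (10) and (12) hold for all time.

### Conclusions

**(1) and (2).** By (9) and (12), $\log(1/\ell_i)$ is comparable to $\tau$ for large $\tau$.

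The functions $r_\pm$ have bounded oscillation. So the area bound and $J\ge\cosh(r/2)$ give $|r_\pm|\le2\log(1/\ell_i)+C$. Essential loops through $\partial Z_i$ have length bounded below. So $J\le\cosh r$, applied in the cyclic cover, gives $|r_\pm|\ge\log(1/\ell_i)-C$. This proves (2).

The $\Theta_j$ have bounded diameter, do not collapse, and move apart. Through a point of $Z_i$ at distance $d$ from $\partial Z_i$ there is an essential loop of length at most $Ce^{-d/2}$. Hence the two-dimensional limits are exactly those based in the $\Theta_j$. This proves (1).

**(3).** Lemma 1 and (11) give
$$E'\le-\tfrac2{C_1}E+2\ell+\epsilon e^{-\tau/4}.$$
By (9), $\ell(\tau')\le2e^{C\delta(\tau-\tau')}\ell(\tau)$ for $\tau'\le\tau$. If $C\delta<\min(1/C_1,1/8)$, it follows that $E\le C'\ell$ for all time.

So at each time some normal geodesic across some collar has $\int u_r^2J\,dr\le C'$. Along it, $u$ varies by at most $C''e^{-L/4}$ on $\{|r|>L\}$, but by at least $\delta/(2k)$ in total. Hence $\max|\nabla u|\ge c_\delta>0$ at all times.

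Take base points at these maxima. Since $K<0$ and $f\to0$, the universal covers subconverge to an eternal flow of complete warped products, each of the form $h+e^{2w}dz^2$. At the base time $w$ is bounded and nonconstant.

By (1), $\partial_z$ spans a simple eigenspace of the Ricci tensor. So isometries preserve this line field and the curvature $|\nabla w|$ of its integral curves. On a homogeneous limit $|\nabla w|$ would be a positive constant, which is impossible for bounded $w$.

**(4).** If (4) fails, this eternal limit has $\mathrm{Ric}\ge-\frac12$. By (1), $\nabla^2w\le(K+\frac12)h$.

Let $\Lambda\in(0,1]$ be the supremum of $|\nabla w|$ over space-time. Parabolic estimates give $|\nabla^2w|\le C\Lambda$. The maximum principle for (8), now without error term, gives $|P|\le C\Lambda^2$. Thus $\nabla^2w\le C_2\Lambda^2h$ with $C_2$ universal.

Start at a point where $|\nabla w|\ge\Lambda/2$ and follow the geodesic in the direction $-\nabla w$ for length $1/(2C_2\Lambda)$. Then $w$ drops by at least $1/(8C_2)$. This contradicts (9) for small $\delta$. ∎

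## 4. A Liouville theorem

We now turn to Theorem A.

**Proposition 2.** *Let $(N^3,g(\tau))$, $\tau\in\mathbb R$, be a complete flow with uniformly bounded geometry. Let $G$ be a closed one-dimensional group of isometries of all $g(\tau)$. Suppose that its generator $X$ is nowhere zero, is $G$-invariant up to sign, and satisfies $|\nabla X|\le C|X|$. If the area $A(\tau)$ of the orbifold $O=N/G$ is bounded, then $f=0$, $\nabla u=0$ and $K=-\frac12$.*

*Proof.* Call a function on $O$ *tame* if it and all its derivatives are bounded. Since $O$ is complete of finite area, tame functions can be integrated by parts. By (2), (4) and (5), the number $A_*=-\int2K\,dA$ is independent of $\tau$.

*The entropy.* We use the expander entropy of [FIN] in Lott's reduced form [L1]. Put $S=2K-q-\frac12f^2$. For tame $\varphi$ such that $d\rho=e^{-\varphi}dA$ is a probability measure, set
$$F=\int(|\nabla\varphi|^2+S)\,d\rho,\qquad W=F-\int\varphi\,d\rho .$$

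Let $\varphi$ evolve by $D\,d\rho=-\Delta e^{-\varphi}\,dA$. This says that $e^{-\varphi-u}$ solves the conjugate heat equation on $N$, and $F$ is Perelman's functional for the potential $\varphi+u$. With $B=\mathrm{Ric}+\nabla^2(\varphi+u)$, Perelman's identities [P1] and (2) give
$$F'=F+2\int|B|^2d\rho,\qquad -\Big(\int\varphi\,d\rho\Big)'=F+1-\tfrac12\int f^2d\rho .$$
By (1), $F=\int(\operatorname{tr}_hB+\frac12f^2)\,d\rho$. Keeping only the horizontal part of $B$, we get
$$W'\ge\mathcal D:=\int\big(2|\mathcal T|^2+\tfrac12f^2\big)d\rho,\qquad \mathcal T=\big(K+\tfrac12-\tfrac12f^2\big)h-du\otimes du+\nabla^2\varphi .\tag{13}$$

*The minimizer.* The constants $e^{\mp\sup|S|/2}$ are sub- and supersolutions of $-4\Delta v+(S+2\log v)v=0$. So there is a solution $v$ between them. Adding a constant to $-2\log v$ gives a normalized $\varphi$ with
$$2\Delta\varphi-|\nabla\varphi|^2+S-\varphi=\nu,\qquad|\varphi+\nu|\le C,\tag{14}$$
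for some constant $\nu=\nu(\tau)$. The derivatives of $\varphi$ are bounded uniformly in $\tau$. Also $d\rho$ is uniformly comparable to $dA/A$, and $\nu=-\log A+O(1)$.

Since $W$ is convex in $e^{-\varphi}$, this critical point is a minimizer, with value $\nu$. The function $\nu$ is continuous. Evolving any minimizer backward and using (13), we see that the lower left derivative of $\nu$ is at least the value of $\mathcal D$ at that minimizer.

*The limit at $-\infty$.* Thus $\nu$ is nondecreasing. It is bounded below because $A$ is bounded. So $\mathcal D\to0$ along some sequence $\tau_i\to-\infty$. Along this sequence,
$$\mathcal E:=S+1+\Delta\varphi=\operatorname{tr}\mathcal T+\tfrac12f^2\longrightarrow0\quad\text{in }L^2(d\rho).$$

Put $\psi=\varphi+\nu+1$. Equation (14) becomes $\Delta\psi-|\nabla\psi|^2-\psi=-\mathcal E$. Hence
$$\int(|\nabla\psi|^2+\psi^2)\,d\rho=\int\mathcal E\psi\,d\rho\to0.$$
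The third derivatives of $\varphi$ are bounded, so integration by parts also gives $\nabla^2\varphi\to0$ in $L^2(d\rho)$.

The trace-free part and the trace of $\mathcal T$ now show that $q$ and $K+\frac12$ tend to zero in $L^2(dA/A)$. Therefore $A_*/A(\tau_i)\to1$, and $A_*>0$. Since $1=e^{\nu+1}\int e^{-\psi}dA$, we obtain $\nu(\tau_i)\to-1-\log A_*$.

*Rigidity.* At any time, testing with the constant $\varphi=\log A$ gives
$$-1-\log A_*\le\nu\le-\frac{A_*}A-\log A-\frac1A\int\big(q+\tfrac12f^2\big)dA .$$
But $-A_*/A-\log A\le-1-\log A_*$ for every $A>0$. So $q=f=0$, the function $\nu$ is constant, and the constant $\varphi$ is a minimizer. Then $\mathcal D=0$ for this minimizer, which gives $K=-\frac12$. ∎

## 5. Subsequential limits

The case of hyperbolic $M$ is known [P2], so we exclude it. We use Bamler's Theorems 1.1 and 1.4(e) in [B0] in the following form, with the hyperbolic pieces truncated at a depth depending on $\mu$.

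**Theorem (Bamler).** *The curvature of $g(\tau)$ is bounded for $\tau\geq 0$. There is $A_0$ such that for each $\mu>0$ there is $B=B(\mu)$ with the following property. For all large $\tau$, there are a metric $g'$ that is $\mu$-close to $g(\tau)$ in $C^{[1/\mu]}$, and a decomposition of $M$ along incompressible tori into $\mu$-necks and $\mu$-pieces.*

- *Each neck is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle, and has diameter greater than $1/\mu$. On it or its double cover, $g'$ is $T^2$-invariant. The orbits have diameter less than $\mu$ and second fundamental form less than $B$.*
- *Each piece has diameter less than $B$, and is hyperbolic or Seifert. Based at the hyperbolic pieces, the flow converges to the hyperbolic components $H_1,\dots,H_p$ of $M$.*
- *On a Seifert piece, $g'-g\to0$ in $C^{[1/\mu]}$, and $g'$ is invariant under a local circle action. The orbits have length $o(1)$ and curvature less than $B$. The base orbifold has curvature bounded by $B$ and area greater than $1/B$. The total area of these bases is less than $A_0$.*

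The last bound, which rests on [BB], is what makes Proposition 2 applicable. The number of pieces is bounded in terms of $\mu$. By Haken finiteness, so is the number of necks.

The injectivity radius of $(\widetilde M,g(\tau))$ is bounded below. Indeed, fix $\mu$. The preimage of a neck consists of copies of $\mathbb R^2\times I$ with bounded second fundamental form, which are not collapsed. If there is a neck, every point is within a bounded distance of one. If there is none, the diameter is bounded, and the universal cover of a closed aspherical manifold always contains a unit ball of definite volume [G]. Volume comparison and the curvature bound finish the argument.

So for $\tau_i\to\infty$ and any $x_i\in\widetilde M$, a subsequence of $(\widetilde M,g(\tau_i+\cdot),x_i,\pi_1M)$ converges smoothly and equivariantly to a *limit* $(N,g(\cdot),x,G)$. Here $G$ is a closed group of isometries of all the metrics, and $N/G$ is the pointed Gromov–Hausdorff limit of $M$.

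For $\beta\in\pi_1M$ with $d(x,\beta x)$ less than the injectivity radius of $\widetilde M$, define
$$|\beta|_x^2=d(x,\beta x)^2+|\mathrm{hol}-\mathrm{Id}|^2,$$
where hol is the holonomy of the corresponding geodesic loop. For other $\beta$, put $|\beta|_x=\infty$.

**Lemma 3.** *Every limit has one of the following types.*

- **(H)** *$N=\mathbb H^3$, and $N/G$ is one of the $H_j$.*
- **(S)** *$N=\mathbb H^2\times\mathbb R$, and the identity component $G^0$ translates the second factor. The quotient $N/G$ is a hyperbolic 2-orbifold of area at most $A_0$, independent of time.*
- **(T)** *$G^0=\mathbb R^2$ acts freely, and its orbits satisfy $|\mathrm{II}|^2\le\frac12$.*

*Type (T) occurs exactly when the base points diverge from the $\mu$-pieces for every $\mu$. Moreover, there are $\varepsilon_*>0$ and $C$ such that, for large $\tau$,*
$$|\beta|_x\le\varepsilon_*\quad\Longrightarrow\quad|\beta|_x\le C\,d(x,\beta x).\tag{15}$$

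*Proof.* Base points at bounded distance from a hyperbolic piece give type (H).

*Necks.* Suppose that the base points diverge from the $\mu$-pieces for every $\mu$. Then larger and larger balls about them lie in $\mu_i$-necks with $\mu_i\to0$. The Riccati equation bounds $\mathrm{II}$ uniformly away from the ends of the necks. The lifted torus actions converge and their lattices become dense, so $G^0=\mathbb R^2$.

Let $Y$ be the shape operator of the orbits, as a matrix in invariant coordinates, and let a prime denote the normal derivative. The flow equation gives
$$\partial_\tau Y=Y''+(\operatorname{tr}Y)Y'+2[Y,Y']+\big(\tfrac12-\operatorname{tr}Y^2\big)Y.$$
Since $Y'$ is self-adjoint, $(\partial_\tau-\Delta_N)|\mathrm{II}|^2\le|\mathrm{II}|^2-2|\mathrm{II}|^4$, as in [LS]. The flow is eternal, so $|\mathrm{II}|^2\le\frac12$.

*Seifert pieces.* Suppose that the base points stay at bounded distance from a Seifert $\mu$-piece. Its fibres are short, so $\dim N/G\le2$.

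Since $\pi_1M$ is torsion-free, counting translates in $\widetilde M$ shows that
$$\operatorname{vol}B(y,r)\le Cr^2l\tag{16}$$
whenever a noncontractible loop of length $l\le r\le2$ passes through $y$. Apply this at a nearly shortest regular fibre meeting a given $r$-ball. It follows that the part of the base under that ball has area at most $Cr^2$. The whole base has area greater than $1/B$, so $\dim N/G=2$.

Consequently, for fixed $r$ and $\tau$ and small $\mu'$, the $r$-ball about the base point at time $\tau_i+\tau$ meets no $\mu'$-neck when $i$ is large. It therefore lies in a Seifert $\mu'$-piece. The normalized generators of the circle actions converge to a nowhere vanishing generator $X$ of $G^0$, invariant under $G$ up to sign. The bases have bounded curvature and do not collapse. As $r\to\infty$ and $\mu'\to0$, they converge smoothly as orbifolds to $N/G$. So $N/G$ has area at most $A_0$ at every time.

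*Proof of (15).* In all cases, no nonzero Killing field in $\operatorname{Lie}G$ has a zero. If (15) failed, there would be $\beta_i,x_i,\tau_i$ with $|\beta_i|_{x_i}\to0$ and $d(x_i,\beta_ix_i)/|\beta_i|_{x_i}\to0$. The fields $y\mapsto\exp_y^{-1}(\beta_iy)/|\beta_i|_{x_i}$ would subconverge to a nonzero element of $\operatorname{Lie}G$ vanishing at $x$. This proves (15).

*End of the Seifert case.* Applying (15) to the fibre class gives $|\nabla X|\le C|X|$ everywhere. So Proposition 2 applies. The pieces are $\pi_1$-injective, so $\widetilde M$ contains their universal covers. These are line bundles over simply connected negatively curved surfaces. Hence $N$ is $\mathbb H^2\times\mathbb R$ itself. ∎

**Lemma 4.** *The diameter of $g(\tau)$, and the number of unit balls needed to cover $(M,g(\tau))$, are at most $e^{o(\tau)}$.*

*Proof.* In a limit of type (T), a minimizing segment $c$ of $N/G$ lifts orthogonally to the orbits. Along it, $-\mathrm{Ric}(\dot c,\dot c)=(\operatorname{tr}\mathrm{II})'+|\mathrm{II}|^2$. So the $\tau$-derivative of its length is at most 2, however long it is.

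Fix $L$. By Lemma 3, for small $\mu$ and large $\tau$, this derivative is at most 3 for every minimizing segment of length $L$ in $M$ that stays $1/\mu$ away from the $\mu$-pieces. A minimizing geodesic spends only a bounded length near those pieces. Hence
$$\tfrac{d^+}{d\tau}\operatorname{diam}\le\tfrac3L\operatorname{diam}+C_L .$$
Since $L$ is arbitrary, the first claim follows. The second follows because there are boundedly many pieces and necks. ∎

By the Margulis lemma, there is $r_0\in(0,1)$ such that every complete hyperbolic 2-orbifold contains an embedded smooth disc of radius $r_0$. Call a point *$\kappa$-central* if its $r_0$-ball is within Gromov–Hausdorff distance $\kappa$ of this disc.

Intervals, and $r_0$-balls in the $H_j$, are a definite distance from the disc. So we can fix small $\kappa$ and $\mu_0$ such that, at late times, every $3\kappa$-central point is within distance 1 of a Seifert $\mu_0$-piece.

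Let $\Omega_r(\tau)$ be the $r$-neighbourhood of the Seifert $\mu_0$-pieces. By Lemma 3, for each $\mu$ the Seifert $\mu$-pieces eventually lie within a bounded distance of $\kappa$-central points. Hence they lie in $\Omega_r(\tau)$ for some $r=r(\mu)$.

## 6. The Killing field of the shortest loop

To pass from subsequential to full convergence, we need errors that are integrable in $\tau$. We obtain them from a canonical approximate Killing field, in the spirit of [CFG]. From now on $\tau$ is large.

Let $\sigma(x)=\min_{\beta\ne1}|\beta|_x$, and fix a small $\varepsilon>0$. Let $U(\tau)\subset M$ be the open set where $\sigma<2\varepsilon$ and the minimum is attained by a single pair $\gamma^{\pm1}$. On $U$ define, up to sign,
$$X(x)=\tfrac12\big(\exp_x^{-1}(\gamma x)-\exp_x^{-1}(\gamma^{-1}x)\big).$$
Define $u,f,P,dA,\Delta,D$ and so on by the formulas of Section 2. By (15), $e^u$ is comparable to $\sigma$. We may assume $u\le0$.

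Define a cutoff supported in $U$ by
$$\zeta=\chi_0(\sigma)\prod_{\beta\ne1,\gamma^{\pm1}}\chi_1(|\beta|_x/\sigma).$$
Here $\chi_0,\chi_1$ are smooth with values in $[0,1]$. The function $\chi_0$ is 1 on $[0,\varepsilon]$ and 0 beyond $3\varepsilon/2$. The function $\chi_1$ is 0 on $[0,1.1]$ and 1 beyond $1.2$. Let $U'$ be the closure of $\{0<\zeta<1\}$.

**Lemma 5.**

1. *On $U$, the quantities $\nabla u,\partial_\tau u,f,P,\zeta$ and all their derivatives are bounded. Equations (2), (3′), (4), (5) and (6) hold up to errors that are $O(e^u)$ with all derivatives. Equation (3) holds up to $O(1)\,dA$.*
2. *$\int_UdA+\int_{U'}e^{-u}dA\le e^{o(\tau)}$.*
3. *For each $r$ and all large $\tau$, we have $\zeta=1$ and $u\le-\tau/3$ on $\Omega_r(\tau)$.*

*Proof.* (1) Fix a point and a time, and write $\gamma=\mathrm{id}+\xi$ in normal coordinates on $\widetilde M$. The field $\xi$ is independent of time. An isometry is determined from its 1-jet by an ordinary differential equation, so $\xi=O(\sigma)$ in every $C^j$.

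Since $\gamma^*g(\tau)=g(\tau)$ for all $\tau$, Taylor expansion gives
$$\mathcal L_\xi g=O(\sigma^2),\qquad X=\xi+O(\sigma^2),$$
with all space and time derivatives.

By (15), $\xi/\sigma$ has a flow box of uniform size. Freeze the coefficients of $g$ along a transversal in this box. The result is a $\xi$-invariant family within $O(\sigma)$ of $g$, which solves the flow equation up to $O(\sigma)$. Applying the computations of Section 2 to it proves the assertions about $u,f,P$ and the equations.

The same expansion shows that all derivatives of $|\beta|_x$ are $O(|\beta|_x)$. By packing in the frame bundle, only boundedly many $\beta$ have $|\beta|_x\le1.2\sigma$. So $\zeta$ has bounded derivatives.

(2) In each unit ball, apply (16) at a point of $U$ where $\sigma$ is nearly minimal. This shows that the ball meets $U$ in $dA$-measure at most $C$.

At a point of $U'$ with $\sigma<\varepsilon$, there is $\beta\ne1,\gamma^{\pm1}$ with $|\beta|_x\le1.2\sigma$. We claim that $\beta$ and $\gamma$ generate $\mathbb Z^2$ if $\varepsilon$ is small. Along a sequence with $\sigma\to0$ and $\tau\to\infty$, their normalized displacement fields converge to elements of $\operatorname{Lie}G$. These are independent, since otherwise one of $\beta\gamma^{\pm1}$ would be shorter than $\gamma$. So the limit has type (T), and $\beta,\gamma$ are independent elements of the torus lattice. This proves the claim.

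Counting the translates by $\beta^i\gamma^j$ with $|i|,|j|\le1/\sigma$ gives $\operatorname{vol}B(x,2)\le C\sigma^2$. Hence each unit ball meets $U'$ in $e^{-u}dA$-measure at most $C$. Now use Lemma 4.

(3) Limits based in $\Omega_r$ have type (S), so the preceding argument gives $\zeta=1$ there. In such a limit, $u+\tau/2$ is constant in space and time, and central points exist at all times.

Let $U_{\max}(\tau)$ be the supremum of $u$ over the $\kappa$-central points. By compactness, $U_{\max}(\tau)\le U_{\max}(\tau-1)-\frac25$ for large $\tau$, and $u\le U_{\max}+o(1)$ on $\Omega_r$. The claim follows. ∎

## 7. Integrability

**Proposition 6.** *For each $r$, the supremum of $|P|+q+|f|+|\nabla f|+e^u$ over $\Omega_r(\tau)$ is bounded, for large $\tau$, by an integrable function of $\tau$.*

*Proof.* Call a quantity *negligible* if it is $O(e^{-c\tau})$ for some $c>0$.

**Step 1: the twisting.** Apply Kato's inequality to (3), multiply by $\zeta$, and integrate by parts. Lemma 5 gives
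$$\frac d{d\tau}\int\zeta e^{-u}|f|\,dA\le C\int_{U'}e^{-u}dA+C\int_UdA .$$
Hence
$$\int\zeta e^{-u}|f|\,dA\le e^{o(\tau)}.\tag{17}$$

For a constant $b\in(0,\frac12)$ to be chosen, put
$$\omega=\frac1{\cosh\big(b(u+\tau/4)\big)},\qquad\vartheta=\frac1{1+e^{2b(u+\tau/4)}},\qquad\eta=\zeta\vartheta .$$
Then $(\omega+\vartheta)e^u\le3e^{-b\tau/4}$. By (17) and Lemma 5(2), the integrals
$$\int_U(\omega+\vartheta)e^udA,\qquad\int_{U'}(\omega+\vartheta)\,dA,\qquad\int\zeta(\omega+\vartheta)\big(|f|+|\nabla f|^2\big)dA\tag{18}$$
are negligible. For the term $|\nabla f|^2$, integrate by parts once.

**Step 2: $I=\int\zeta\omega\,dA$ is negligible.** Fix a small $\mu$, and consider the part of $U$ at distance at least $1/\mu$ from the $\mu$-pieces.

There $\gamma$ is the time-one map of a Killing field $X'$ of the torus action for $g'$. The quotient of $g'$ by $X'$ has the form $dr^2+J(r)^2dy^2$. Twice its curvature is the divergence of the bounded field $V=-2(\log J)'\partial_r$. The quantities computed from $(g,X)$ and $(g',X')$ differ by $O(\mu+e^u)$. In limits of type (T) we have $q\le|\mathrm{II}|^2\le\frac12$. Thus, for small $\mu$,
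$$P=1-q+2K\ge\tfrac13+\operatorname{div}V-C_\mu e^u .$$

Cut $V$ off between distances $1/\mu$ and $2/\mu$ from the pieces. Within distance $2/\mu$ of the pieces, $\omega$ is negligible: $u\le-\tau/3$ near the Seifert pieces, and $u\ge-C_\mu$ near the hyperbolic ones.

Since $|\nabla\omega|+|D\omega|\le Cb\,\omega$, equations (2) and (18) give
$$I'\le\big(C_\mu b-\tfrac13\big)I+\text{negligible}.$$
Choosing $b$ small proves the claim.

The derivatives of $\vartheta$ are $O(\omega)$. So $\int(|\nabla\eta|+|\nabla^2\eta|+|D\eta|)\,dA$ is also negligible.

**Step 3: the energy.** Put $E=\int\eta q\,dA$ and $\Pi=\int\eta|P|\,dA$. By (2), (4), (5) and Steps 1 and 2, up to negligible terms,
$$E'\le-\int\eta Q\,dA,\qquad\Pi'\le-\Pi+\int\eta Q\,dA,\qquad\Big(\int\eta\,dA\Big)'\le\Pi .$$
Therefore $\int\eta Q\,dA$ and $\Pi$ are integrable in $\tau$, and $\int\eta\,dA$ is bounded. By Cauchy–Schwarz,
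$$m(\tau)=\int|\operatorname{div}(\eta\nabla u)|\,dA$$
is square integrable.

**Step 4: pointwise bounds.** Let $\mathcal B\subset\widetilde M$ be a ball of fixed small radius about a lift of a point of $\Omega_r(\tau)$. By Lemma 3, at times in $[\tau-2,\tau]$ it projects into $\Omega_{r'}$ for some $r'=r'(r)$. There $\eta\ge\frac12$.

The Seifert bases do not collapse. So the multiplicity of $\mathcal B\to M$ is at most $C_r$ divided by the fibre length, which is at most $C_re^{-u}$. Hence, for $\phi\ge0$,
$$\int_{\mathcal B}\phi\,dV\le C_r\int\eta\phi\,dA.\tag{19}$$
By (18) and interpolation, $f$ and its derivatives are negligible on $\mathcal B$.

To estimate $q$ we use truncation, as in [BG]. Testing $\operatorname{div}(\eta\nabla u)$ against $u-c$ truncated at $\pm a$ gives
$$\int_{\{|u-c|<a\}}\eta q\,dA\le a\,m .$$
Let $c$ be a median of $u$ on $\mathcal B$. By (19) and the Sobolev–Poincaré inequality,
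$$\operatorname{vol}\big(\mathcal B\cap\{|u-c|>a\}\big)\le C(m/a)^3.$$
Thus $\|u-c\|_{L^2(\mathcal B)}\le Cm$. Caccioppoli's inequality gives
$$\int_{\mathcal B/2}q\,dV\le C\Big(m^2+\int\eta Q\,dA\Big).$$

On $\mathcal B$, the function $u+\tau/2$ solves the heat equation of $g$ up to a negligible term. By (5), $P$ solves a linear parabolic equation with bounded coefficients, whose source is $Q$ plus a negligible term. Apply interior parabolic estimates first to $du$, which also bounds $Q$, and then to $P$. At the centre of $\mathcal B$ we obtain
$$q+|P|\le C_r\int_{\tau-2}^\tau\Big(m^2+\Pi+\int\eta Q\,dA\Big)d\tau'+\text{negligible}.$$
The right side is integrable by Step 3. ∎

## 8. Proof of Theorem A

Part (3) is Lemma 4.

**Distances converge.** A *track* is a solution of $x'(\tau)=-\nabla u$. We claim that for each $r$ there is an integrable function $\epsilon_r$ such that any two tracks satisfy
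$$\Big|\frac d{d\tau}\,d_\tau(x(\tau),y(\tau))\Big|\le\epsilon_r(\tau)\quad\text{whenever }x(\tau)\in\Omega_r(\tau)\text{ and }d_\tau(x,y)\le r.\tag{20}$$

By (6) and Proposition 6, it suffices to bound $\int\theta(\dot c)^2$ along a minimizing geodesic $c$ of $M$. Lift $c$ to $\widetilde M$. Neither of the points $\gamma^{\pm1}c(a)$ is closer than $c(a)$ to an earlier point of $c$. Expanding the distance to second order gives
$$|\theta(\dot c(a))|\le Ce^u/\min(a,1).$$
Since also $|\theta(\dot c)|\le1$, we get $\int\theta(\dot c)^2\le C_r\sup_ce^u$. This proves (20).

**Pieces persist and converge.** Let $x$ be $\kappa$-central at a late time. As long as its track is $3\kappa$-central, the track lies in $\Omega_1$. By (20), distances near it then change in total by much less than $\kappa$. So the track is $2\kappa$-central forever.

Call a track *persistent* if it is $2\kappa$-central at all late times. Along a persistent track, (20) shows that the balls of each fixed radius form a Gromov–Hausdorff Cauchy family. Hence $(M,g(\tau),x(\tau))$ converges. By Lemma 3 the limit is a finite-area hyperbolic orbifold, and the universal covers converge to $\mathbb H^2\times\mathbb R$.

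**Finitely many tracks suffice.** By (20), the distance between two persistent tracks either converges or tends to infinity. A family of pairwise diverging persistent tracks has bounded size, because the $\mu_0$-pieces have bounded number and diameter. Choose a maximal such family $x_1,\dots,x_l$, with limits $O_1,\dots,O_l$. Choose $R$ so that all $3\kappa$-central points of each $O_j$ lie within distance $R$ of its base point.

Let $y$ be $\kappa$-central at a late time $\tau_0$. Its track is persistent. By maximality, it stays at bounded distance from some $x_j$, and hence is eventually within $R+1$ of $x_j$. If $\tau_0$ is large, (20) prevents this distance from crossing the interval $[R+1,R+2]$ after time $\tau_0$. So $y$ was already within $R+2$ of $x_j(\tau_0)$.

Thus, for each $\mu$, all Seifert $\mu$-pieces stay within a bounded distance of the $x_j$. Adding one base point for each of $H_1,\dots,H_p$ proves part (1).

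**The decomposition.** Truncate the cusps so deeply that the corresponding regions $M_j(\tau)\subset M$ contain all the $\mu_0$-pieces. For small $\mu$ and large $\tau$, each $M_j(\tau)$ lies in a $\mu$-piece. By the smooth convergence in Lemma 3, it is diffeomorphic to the truncation of $O_j$, or Seifert fibred over it.

This $\mu$-piece lies in turn in the region given by a deeper truncation. So the tori of $\partial M_j(\tau)$ are $\pi_1$-injective in the piece, and hence in $M$. They lie in $\mu_0$-necks, where every incompressible torus is parallel to the boundary. Therefore each complementary component is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle.

Finally, the limiting quotient metrics are independent of time. For $|\tau'-\tau|\le1$, the tori at time $\tau'$ therefore lie in disjoint product neighbourhoods of the tori at time $\tau$, and are isotopic to them. This proves part (2). ∎
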